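\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\Lg}{|\log\epsilon|}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\bu}{\mathbf u}

\begin{document}

\title[Spiral dynamics of a vortex pair]{Spiral dynamics of a vortex pair for the Gross-Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
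We prove that two degree-one vortices of the planar Gross-Pitaevskii equation spiral apart at the rate predicted by Ovchinnikov and Sigal. Let $\epsilon$ be the core size and let $T>0$ be arbitrary. Every smooth even solution which starts close to a product of two vortices at $\pm1$ stays uniformly close to a product of two vortices at $\pm\xi(t)$ for $0\le t\le T\epsilon^{-4}$, and
\[
|\xi(t)|=(1+3\pi\epsilon^4t)^{1/6}+O(\epsilon^{1/2}).
\]
The vortex profile was previously described on bounded time intervals, and the vorticity up to times of order $\Lg$. The proof rests on a local energy decay estimate outside the vortices which needs no dispersive information on their cores.
\end{abstract}

\maketitle

\section{Introduction}

A vortex in a superfluid is carried by the flow which the other vortices generate. The medium is compressible, so this motion emits sound, and the sound takes energy away from the vortices. The loss during one revolution is tiny, and the point vortex model ignores it, but it accumulates. We study this effect for the Gross-Pitaevskii equation
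\begin{equation}\label{GP}
iu_t+\Delta u+\frac1{\epsilon^2}(1-|u|^2)u=0,\qquad x\in\R^2\simeq\mathbb C,
\end{equation}
where the small parameter $\epsilon>0$ is the size of a vortex core.

In the point vortex model, two vortices of degree one placed at $\pm1$ rotate on the unit circle forever. Ovchinnikov and Sigal \cite{OS1,OS2} predicted that they drift apart instead, with a separation growing like $t^{1/6}$. In the units of \eqref{GP}, this drift becomes of order one at times of order $\epsilon^{-4}$. We prove their law on that time scale. Informally:
\begin{enumerate}[label=(\roman*)]
\item The solution remains a product of two standard vortices, up to a uniformly small error, during $O(\epsilon^{-4})$ revolutions.
\item At each instant the vortices move with the point vortex velocity to leading order, while their separation follows the $t^{1/6}$ law.
\item The energy lost by the pair leaves as an explicit quadrupole wave.
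\end{enumerate}

\subsection{Background and statement of the main results}
Let $W=w(r)e^{i\theta}$ be the degree-one solution of $\Delta W+(1-|W|^2)W=0$. The profile $w$ increases from $0$ to $1$, with $w'(0)>0$ and $\partial_r^l(1-w^2)=O(r^{-2-l})$ at infinity \cite{CEQ,HH}.

Neu \cite{Neu} found formally that vortices of \eqref{GP} obey the Helmholtz-Kirchhoff system as $\epsilon\to0$. For two vortices of degree one at $\pm\xi$, this system reads $\dot\xi=i\xi/|\xi|^2$. Convergence of the vorticity was proved in \cite{CJ,LX,BJS}. Jerrard and Spirn \cite{JS1,JS2} made it quantitative, and reached times of order $\Lg$ in a weak norm.

The result closest to ours is due to del Pino, Juneman and Musso \cite{DJM}. For any collisionless $n$-vortex trajectory on a fixed interval $[0,T]$, they construct a solution which is a product of standard vortices up to a uniform error $O(\epsilon^2\Lg^2)$. They also identify the first radiative correction to the motion. They point out that the spiral dynamics of two equal vortices has had no rigorous description.

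Our main result replaces the interval $[0,T]$ by $[0,T\epsilon^{-4}]$ for this configuration. It applies to all smooth even data near the product of two vortices, including the product itself.

\begin{theorem}\label{main}
For every $T>0$ there exist $C,\epsilon_0>0$ with the following property. Let $0<\epsilon<\epsilon_0$, and let $z_0\in\bigcap_kH^k(\R^2)$ be even, with $\|z_0\|_{H^2}\le\epsilon^{1/2}$. Let $u_\epsilon$ be the solution of \eqref{GP} with
\[
u_\epsilon(x,0)=W\Big(\frac{x-1}\epsilon\Big)W\Big(\frac{x+1}\epsilon\Big)+z_0\Big(\frac x\epsilon\Big).
\]
Then there is a $C^1$ curve $\xi$, with $|\xi(0)-1|\le\epsilon$, such that for all $0\le t\le T\epsilon^{-4}$
\begin{gather}
\sup_{x\in\R^2}\Big|u_\epsilon(x,t)-W\Big(\frac{x-\xi(t)}\epsilon\Big)W\Big(\frac{x+\xi(t)}\epsilon\Big)\Big|\le C\epsilon^{1/2}\Lg^2,\label{profile}\\
\Big||\xi(t)|-(1+3\pi\epsilon^4t)^{1/6}\Big|+\Big|\dot\xi(t)-\frac{i\xi(t)}{|\xi(t)|^2}\Big|\le C\epsilon^{1/2}.\label{law}
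\end{gather}
\end{theorem}

By \eqref{profile}, all zeroes of $u_\epsilon$ lie within $O(\epsilon^{3/2}\Lg^2)$ of $\pm\xi(t)$, with total degree one near each point. By \eqref{law}, $\epsilon^{-4}$ is the exact time scale on which the separation departs from its Helmholtz-Kirchhoff value. Since $T$ is arbitrary, the separation may grow by any prescribed factor.

The second result describes the radiation. Fix a smooth nonincreasing function $\chi_0$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $e_\epsilon(u)=\frac12|\nabla u|^2+\frac1{4\epsilon^2}(1-|u|^2)^2$.

\begin{theorem}\label{rad}
In the setting of Theorem \ref{main} there is $\delta=\delta(T)>0$ such that, for $0\le t\le T\epsilon^{-4}$,
\[
\int\chi_0\Big(\frac{\epsilon|x|}\delta\Big)\big[e_\epsilon(u_\epsilon(0))-e_\epsilon(u_\epsilon(t))\big]dx=\frac\pi3\log(1+3\pi\epsilon^4t)+O(\epsilon^{1/2}).
\]
Moreover, for $|y|\ge\delta\epsilon^{-2}$ we can write $u_\epsilon(\epsilon y,t)=\sqrt\rho\,e^{i\varphi}$ with
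\[
\int_{|y|\ge\delta\epsilon^{-2}}|\nabla_y(\varphi-\varphi_*)|^2+|\rho-\rho_*|^2+|\nabla_y(\rho-\rho_*)|^2\,dy\le C\epsilon .
\]
Here $(\rho_*,\varphi_*)$ is the outgoing wave \eqref{wave}, evaluated at $(y,\epsilon^{-2}t)$.
\end{theorem}

These statements have limits. The strongest form of the prediction in \cite{OS2} concerns $t\to\infty$ at fixed $\epsilon$, and we do not prove it. We use the symmetry $u(-x)=u(x)$ in an essential way. The error $\epsilon^{1/2}$ is not claimed to be optimal: on bounded intervals, the solutions constructed in \cite{DJM} are described more accurately, and for general $n$.

\subsection{Related literature}
\begin{itemize}[leftmargin=*]
\item The formal law is not ours. Besides \cite{OS1,OS2}, the emission of sound by a rotating pair was computed for a classical fluid by Klyatskin \cite{Kly}. It belongs to the theory of aerodynamic sound begun by Lighthill \cite{Lig}, whose wave equation for the density underlies Lemma \ref{monopole}.
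\item Gravejat, Pacherie and Smets \cite{GPS} proved a nonlinear coercivity estimate near $W$, and asked whether it could extend the description of vortex dynamics to longer times. It is our only input on the cores. In particular, we do not use the linear theory of \cite{CGP,LSS}.
\item The construction of \cite{DJM} has been extended to vortex filaments in three dimensions, on compact time intervals, in \cite{DJMW}.
\item Locating vortices by moments of the vorticity, and controlling their motion by a surplus energy, follows \cite{CJ,LX,JS1,JS2}. Energy-momentum functionals go back to Arnold \cite{Arn}, and a localized one is central in \cite{DJM}. We also use relative energies \cite{Daf} and Morawetz multipliers \cite{Mor}, with corrections depending on the angular mode as in \cite{DR}.
\end{itemize}

\section{Strategy of the proof}

\subsection{Scaling and conservation laws}
From now on we work with $u(x,t)=u_\epsilon(\epsilon x,\epsilon^2t)$. It solves
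\begin{equation}\label{GP1}
iu_t+\Delta u+(1-|u|^2)u=0,\qquad u(0)=U_{a_0}+z_0,
\end{equation}
where $U_a(x):=W(x-a)W(x+a)$ and $a_0:=\epsilon^{-1}$. The time interval is $[0,T\epsilon^{-6}]$. The expected radius and angular velocity are
\[
\ell(t):=(\epsilon^{-6}+3\pi t)^{1/6},\qquad\omega(t):=\ell(t)^{-2}.
\]
Write $\rho=|u|^2=1+\eta$, $j=\Im(\bar u\nabla u)$, $\mathbb S=\Re(\nabla u\otimes\nabla\bar u)$ and $e=\frac12|\nabla u|^2+\frac14\eta^2$. Then
\begin{equation}\label{cons}
\begin{gathered}
\eta_t=-2\dv j,\qquad e_t=\dv\Re(\bar u_t\nabla u),\\
j_t=-2\dv\mathbb S-\nabla\big(\eta+\tfrac12\eta^2-\tfrac12\Delta\eta\big).
\end{gathered}
\end{equation}
Where $u=\sqrt\rho\,e^{i\varphi}$ does not vanish, we have $e=\frac12\rho|\nabla\varphi|^2+\frac{|\nabla\rho|^2}{8\rho}+\frac14\eta^2$ and
\begin{equation}\label{hydro}
\rho_t=-2\dv(\rho\nabla\varphi),\qquad\varphi_t=-|\nabla\varphi|^2+1-\rho+\frac{\Delta\sqrt\rho}{\sqrt\rho}.
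\end{equation}

\subsection{Energy estimates}
A pair at $\pm a$ has energy $-2\pi\log|a|$, up to a constant, and angular momentum $L=-2\pi|a|^2$. So the energy minus $\frac\omega2L$ has a nondegenerate minimum at $|a|=\ell$. This is the energy in the rotating frame. For sound waves it is positive only where the frame moves slower than sound, so we cut it off at a radius $R=\delta\epsilon^{-2}$. Outside this radius we use the energy relative to an explicit outgoing wave.

The cut-off creates a flux, of size $\epsilon^2$ times the energy of the remainder near $|x|=R$. A direct use of Gr\"onwall's inequality would stop after $O(\Lg)$ revolutions. We show instead that the time integral of this flux is small, because the remainder crosses the region $|x|\simeq R$ in a time of order $R$.

The proof uses a Morawetz multiplier whose gradient is of size $R^{-1}(|x|/R)^4$ for $|x|\le R$. At the vortices this weight is of order $\epsilon^6$, the inverse of the length of our time interval. Whatever happens near the cores is therefore harmless. The exponent four is the critical one in a Hardy inequality for angular modes of order at least two, and this is why we assume evenness. The radial mode needs a separate argument. It uses the fact that the trace of the quadratic part of the momentum flux is a multiple of the energy density.

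\subsection{Notation and outline of the paper}
Set $\Lambda=2(1+3\pi T)^{1/6}$ and
\[
\lambda_0=\epsilon^{-1/2},\qquad r_0=4\Lambda\epsilon^{-1},\qquad R=\delta\epsilon^{-2},\qquad r_1=\epsilon^{-6}.
\]
We write $r=|x|$, $\sigma=r/R$, $\chi_\lambda(x)=\chi_0(r/\lambda)$, $\chi=\chi_R$ and $\cA=\{R\le r\le2R\}$.

The number $\delta\in(0,1)$ is fixed at the very end, in terms of $T$. \emph{The constants in $\lesssim$ and $O(\cdot)$ may depend on $T$ and $\delta$. Constants called $C$ or $c$ do not depend on $\delta$, and $C_0$ denotes an absolute constant.} The parameter $\epsilon$ is small in terms of all of these.

Section \ref{static} contains the estimates at a fixed time. Section \ref{motion} treats the motion of the vortices and constructs the outgoing wave. Local energy decay is proved in Section \ref{decay}, and the theorems in Section \ref{final}.

\section{Estimates near a pair of vortices}\label{static}

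In this section $u$ is smooth and even, $\frac12\le\epsilon|a|\le\Lambda$, and $d(u,a)\le\epsilon^{1/4}$, where
\[
d(u,a):=\|u-U_a\|_{L^\infty(\R^2)}+\|\nabla(u-U_a)\|_{L^2(B_{2R})}+\big\||u|^2-|U_a|^2\big\|_{L^2(B_{2R})}.
\]
Differentiating $U_a$ in $a$ shows that $d(u,a')\lesssim d(u,a)+|a-a'|$ when $|a-a'|\le1$.

Let $\varphi_a=\arg(x^2-a^2)$ and $v_a=\nabla\varphi_a$. Let $\Omega_\lambda$ be the complement of the two discs $B_\lambda(\pm a)$, and put $\Omega=\Omega_{\lambda_0}$. We define
\[
\psi:=\big(1-\chi_1(x-a)\big)\big(1-\chi_1(x+a)\big)\arg(u/U_a),\qquad q:=|\nabla\psi|^2+\eta^2+|\nabla\eta|^2 .
\]
Then $\psi$ is even, $u=\sqrt\rho\,e^{i(\varphi_a+\psi)}$ in $\Omega_2$, and, with $d=d(u,a)$,
\[
|\psi|\lesssim d,\qquad\|\nabla\psi\|_{L^2(B_{2R})}\lesssim d\Lg^{1/2},\qquad\|\eta\|_{L^2(B_{2R})}\lesssim1 .
\]

\subsection{Centre and angular momentum}
Let $\zeta(y)=y\,\chi_{1/(8\epsilon)}(y)\in\mathbb C$, and set
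\[
\cC(u,a'):=\frac12\int\zeta(x-a')\operatorname{curl}j,\qquad L(u):=\int\chi\,(x^\perp\cdot j-2\rho).
\]

\begin{lemma}\label{centre}
We have $j=v_a+\nabla\psi+\mathsf r$ with $\|\mathsf r\|_{L^1(B_{2R})}\lesssim1$. For $|a'-a|\le1$,
\[
\cC(u,a')=\pi(a-a')+O\big(d\Lg^{1/2}+\epsilon^{1/2}\big),\qquad D_{a'}\cC(u,a')=-\pi I+O(\epsilon).
\]
Moreover,
\begin{equation}\label{angmom}
\big|L(u)+2\pi|a|^2\big|\le CR\int_{\Omega\cap B_{2R}}q+O(\epsilon^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
In $\Omega_2$ we have $\mathsf r=\eta(v_a+\nabla\psi)$. Let $\mathsf r_a=(|U_a|^2-1)v_a$, which is bounded in $L^1$. By Cauchy-Schwarz in $\Omega_2$, and directly in $B_2(\pm a)$,
\[
\|\mathsf r-\mathsf r_a\|_{L^1(B_{2R})}\lesssim d\Lg^{1/2}.
\]
Since $\operatorname{curl}v_a=2\pi(\delta_a+\delta_{-a})$, we have
\[
\cC(u,a')=\pi(a-a')-\frac12\int\nabla^\perp\zeta(x-a')\cdot\mathsf r .
\]
The bound $|\nabla^2\zeta|\lesssim\epsilon$ gives the formula for the derivative. Put $y=x-a$. For $|y|\le1/(10\epsilon)$, the matrix $\nabla\zeta(x-a')$ is constant, and $\mathsf r_a$ is an odd function of $y$ plus $O(\epsilon\langle y\rangle^{-2}+\epsilon^2|y|^{-1})$. On the rest of the support of $\zeta(\cdot-a')$ we have $\mathsf r_a=O(\epsilon^3)$. Hence $\mathsf r_a$ contributes $O(\epsilon\Lg)$, which gives the formula for $\cC$.

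Integrating on circles, we find $\int\chi(x^\perp\cdot v_a-2)=-2\pi|a|^2$ and $\int\chi\,x^\perp\cdot\nabla\psi=0$. It remains to bound $\int\chi(x^\perp\cdot\mathsf r-2\eta)$. The disc $B_{r_0}$ contributes $O(\epsilon^{-1})$. Outside it, the integrand is $\chi\eta(x^\perp\cdot v_a-2)+\chi\eta\,\partial_\theta\psi$, and $x^\perp\cdot v_a-2=O(\epsilon^{-2}r^{-2})$. This proves \eqref{angmom}.
\end{proof}

\subsection{Coercivity}
We use the following result of Gravejat, Pacherie and Smets \cite[Theorem 1]{GPS}. Set
\begin{gather*}
\|V\|_H^2=\int|\nabla(V\overline W)|^2+(1-|W|^2)|\nabla V|^2,\\
d_E(V,W)=\|V-W\|_H+\big\||V|^2-|W|^2\big\|_{L^2}.
\end{gather*}
There are $\kappa_1,\kappa_2>0$ such that, if $d_E(V,W)<\kappa_2$, then
\begin{equation}\label{GPS}
\lim_{\lambda\to\infty}\int_{B_\lambda}\big(e(V)-e(W)\big)\ge\kappa_1\inf_{\alpha\in\R,\,y\in\R^2}d_E\big(e^{-i\alpha}V(\cdot+y),W\big)^2 .
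\end{equation}
Note that $\|V\|_{H^1(B_2)}\le C_0\|V\|_H$, because $|\nabla W|$ is bounded below on $B_2$.

We also need the Brezis-Gallouet inequality \cite{BG} in the following form. Let $D$ be either $\Omega$ or a disc of radius between $1$ and $\epsilon^{-1}$. If $\|g\|_{H^2(D)}\le\epsilon^{-K}$, then
\begin{equation}\label{BG}
\operatorname{osc}_Dg\le C_K\Lg^{1/2}\big(\|\nabla g\|_{L^2(D)}+\epsilon\big).
\end{equation}
Indeed, after subtracting its mean if $D$ is a disc, $g$ extends to $\R^2$ with comparable Dirichlet integral and with $H^2$ norm at most $\epsilon^{-K'}$. One then applies Cauchy-Schwarz to $\int|\hat g|$, separately on the frequencies between $\epsilon^{K'+1}$ and $\epsilon^{-K'-1}$ and on the others.

Apply Green's formula to $\log|x^2-a^2|$, and use $\int_{B_\lambda}e(W)=\pi\log\lambda+\text{const}+O(\lambda^{-2})$. For $\lambda\simeq\lambda_0$ this gives
\begin{equation}\label{renorm}
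\frac12\int_{\Omega_\lambda}\chi|v_a|^2+2\int_{B_\lambda}e(W)=c_R-2\pi\log|a|+O(\epsilon),
\end{equation}
where $c_R=4\pi\log R+\text{const}$. We define the surplus energy
\[
\Sigma(u,a):=\int\chi\,e(u)-c_R+2\pi\log|a| .
\]

\begin{proposition}\label{coercive}
\emph{(i)} We have $\Sigma(u,a)\ge c\int_\Omega\chi q-O(\epsilon)$.

\emph{(ii)} Suppose also that $\cC(u,a)=0$, that $\|u-U_a\|_{H^2}\le\epsilon^{-K}$, and that
\[
\Sigma(u,a)+\int_{\Omega\cap B_{2R}}q+\|u-U_a\|_{L^\infty(\Omega)}^2\le\tau^2,\qquad\epsilon^{1/2}\le\tau\le\epsilon^{1/3}.
\]
Then $d(u,a)\lesssim\tau\Lg^{3/2}$, with a constant depending also on $K$.
\end{proposition}

\begin{proof}
Put $\mathcal I=\int_\Omega\chi q$, and let $J$ be a large absolute integer. We can choose $\lambda=2^i\lambda_0$, with $0\le i<J$, such that the annulus $\cA'=\{\lambda\le|x-a|\le2\lambda\}$ satisfies $\int_{\cA'}q\le\mathcal I/J$.

\textbf{Step 1: Outside the cores.} In $\Omega_\lambda$ we have $|v_a|\lesssim\epsilon^{1/2}$, so
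\[
e(u)\ge\tfrac12|v_a|^2+v_a\cdot\nabla\psi+\tfrac1{10}q-C_0|v_a|^4,\qquad\int_{\Omega_\lambda}|v_a|^4\lesssim\epsilon .
\]
We integrate $\chi v_a\cdot\nabla\psi$ by parts. On $\cA$ we have $v_a\cdot\nabla\chi=O(\epsilon^6)$. On $\partial B_\lambda(\pm a)$, the normal component of $v_a$ is $O(\epsilon)$ and has mean zero. The trace and Poincar\'e inequalities on $\cA'$ therefore bound the integral by $O(\epsilon\lambda\,\mathcal I^{1/2}+\epsilon^2)$. Thus
\begin{equation}\label{out}
\int_{\Omega_\lambda}\chi e(u)\ge\frac12\int_{\Omega_\lambda}\chi|v_a|^2+\frac1{10}\int_{\Omega_\lambda}\chi q-O(\epsilon^{1/2}\mathcal I^{1/2}+\epsilon).
\end{equation}

\textbf{Step 2: Inside the cores.} Use the coordinate $y=x-a$. On $\cA'$ the phase of $u$ is $\theta(y)+\psi_1$, where $\psi_1=\psi+\arg(x+a)$ and $|\nabla\psi_1|\le|\nabla\psi|+O(\epsilon)$. Let $\alpha_1$ be the mean of $\psi_1$ on $\cA'$. Define $V=u$ for $|y|\le\lambda$, and
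\[
V=\big(\chi_\lambda\rho+(1-\chi_\lambda)w^2\big)^{1/2}\exp i\big(\theta+\alpha_1+\chi_\lambda(\psi_1-\alpha_1)\big)\qquad\text{for }|y|\ge\lambda .
\]
Then $V=e^{i\alpha_1}W$ for $|y|\ge2\lambda$. The product of $\nabla\theta$ with a gradient integrates to zero on circles. So Poincar\'e's inequality gives
\begin{equation}\label{ext}
\int_{\cA'}\big(e(V)-e(W)\big)\le C_0\mathcal I/J+O(\epsilon).
\end{equation}

Since $d\le\epsilon^{1/4}$ and $\epsilon\lambda\lesssim\epsilon^{1/2}$, we have $d_E(e^{-i\alpha_1}V,W)\lesssim\epsilon^{1/4}\Lg$, and \eqref{GPS} applies. Choose $\alpha_2$ and $y_0$ such that $\mathcal D:=d_E(e^{-i\alpha_2}V(\cdot+y_0),W)$ is within $\epsilon$ of the infimum. Both $|V|^2$ and $|V(\cdot+y_0)|^2$ are close to $|W|^2$ in $L^2$, so $y_0=o(1)$. Set $\hat a=a+y_0$, $\hat W=W(\cdot-\hat a)$ and $\hat z=e^{-i\alpha_2}u-\hat W$. Then
\begin{equation}\label{core}
\big\|\nabla(\hat z\overline{\hat W})\big\|_{L^2(B_\lambda(a))}+\big\|\rho-|\hat W|^2\big\|_{L^2(B_\lambda(a))}+\|\hat z\|_{H^1(B_2(\hat a))}\le C_0\mathcal D .
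\end{equation}
For $\lambda_0\le|y|\le\lambda$, writing $u\overline{\hat W}$ in polar form shows that
\[
q\le C_0\big(|\nabla(\hat z\overline{\hat W})|^2+(\rho-|\hat W|^2)^2\big)+O(|y|^{-4}+\epsilon^2).
\]
Hence the integral of $q$ over this region is at most $C_0\mathcal D^2+O(\epsilon)$.

We now add \eqref{out} to twice the inequality \eqref{GPS}, and use \eqref{renorm}, \eqref{ext} and evenness. For an absolute constant $c>0$ we obtain
\[
\Sigma\ge c(\mathcal I+\mathcal D^2)-C_0\mathcal I/J-O(\epsilon^{1/2}\mathcal I^{1/2}+\epsilon).
\]
Taking $J$ large proves (i), and shows that $\mathcal D^2\lesssim\Sigma+O(\epsilon)$.

\textbf{Step 3: Proof of (ii).} Now $\mathcal D\lesssim\tau$. Apply \eqref{BG} to $\hat z\overline{\hat W}$ on $B_\lambda(a)$, and to $\hat z$ on $B_2(\hat a)$. With \eqref{core}, this gives
\[
\|\hat z\|_{L^\infty(B_\lambda(a))}\lesssim\tau\Lg^{1/2},\qquad\text{and then}\qquad\|\nabla\hat z\|_{L^2(B_\lambda(a))}\lesssim\tau\Lg .
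\]
Comparing $e^{i\alpha_2}\hat W$ with $U_a$ on $\partial B_\lambda(a)$, we find $|e^{i\alpha_2}-W(x+\hat a)|\lesssim\tau\Lg^{1/2}$ in $B_\lambda(a)$. Therefore the three norms in $d(u,\hat a)$, restricted to $B_\lambda(\pm a)$, are $O(\tau\Lg)$. The same holds on $\Omega_\lambda$ by hypothesis, because replacing $a$ by $\hat a$ costs $O(\lambda^{-1})$ there.

Thus $d(u,\hat a)\lesssim\tau\Lg$. Lemma \ref{centre}, applied at $\hat a$ with $a'=a$, gives $|a-\hat a|\lesssim\tau\Lg^{3/2}$, and (ii) follows.
\end{proof}

\section{The moving pair and the outgoing wave}\label{motion}

\subsection{The Cauchy problem}
Let $U=U_{a_0}$. By \cite{BS}, problem \eqref{GP1} has a unique global solution with $z:=u-U\in C(\R;H^1)$, and the quantity
\[
\tfrac12\|\nabla z\|_2^2-\Re\int\Delta U\,\bar z+\tfrac14\|\eta\|_2^2
\]
is conserved. The solution is even by uniqueness. By standard persistence of regularity, $z$ is smooth in time with values in every $H^k$.

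\begin{lemma}\label{growth}
If $|u|\le2$ on $[0,t]$ and $t\le T\epsilon^{-6}$, then $\|z(t)\|_{H^2}\le\epsilon^{-K}$ for an absolute constant $K$.
\end{lemma}

\begin{proof}
The norms $\|\Delta U\|_{H^1}$, $\|\nabla U\|_4$ and $\|1-|U|^2\|_{H^1}$ are bounded uniformly in $\epsilon$. We have $\frac d{dt}\|z\|_2\le\|\Delta U\|_2+2\|\eta\|_2$, so the conservation law gives $\|z\|_{H^1}+\|\eta\|_2\lesssim(1+t)^2$. The Strichartz estimate for $iz_t+\Delta z=\eta u-\Delta U$ then bounds $\nabla u$ in $L^4([0,t]\times\R^2)$ by a power of $1+t$.

We conclude with a modified energy, in the manner of \cite{PTV}. The equation gives
\[
\frac d{dt}\|u_t\|_2^2=-2\int\eta_t\Im(\bar uu_t),\qquad\Im(\bar uu_t)=\tfrac12\Delta\eta-|\nabla u|^2-\eta-\eta^2 .
\]
Hence
\[
\frac d{dt}\Big(\|u_t\|_2^2-\int\big(\tfrac12|\nabla\eta|^2+\eta^2+\tfrac23\eta^3\big)\Big)=2\int\eta_t|\nabla u|^2\le8\|u_t\|_2\|\nabla u\|_4^2 .
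\]
So $\|u_t\|_2$, and with it $\|\Delta z\|_2$, is bounded by a power of $1+t$.
\end{proof}

\subsection{Definition of the wave}
Let $a(t)$ be a $C^1$ curve on an interval $[0,t_*]$, with $|a|$ close to $\ell$. We first smooth its angle, using only its past. Set $\vartheta(t)=\arg a(t)-\int_0^t\omega$ for $t\ge0$, and $\vartheta(t)=\vartheta(0)$ for $t\le0$. Fix $\Upsilon\in C_c^\infty(0,1)$ with integral one, and define
\[
\vartheta_*(t)=\int\Upsilon(t')\,\vartheta(t-\epsilon^{-2}t')\,dt',\qquad b(t)=\ell(t)\exp\Big(i\int_0^t\omega+i\vartheta_*(t)\Big).
\]
Let $k=k(\omega)>0$ solve the dispersion relation $k^2(2+k^2)=4\omega^2$, and let
\[
G(r,\omega)=\frac{\pi k^2}{4i}H_2^{(2)}(kr)\,e^{i\sqrt2\omega r},
\]
where $H_2^{(2)}$ is the Hankel function. Put $\iota(s)=\chi_0(\epsilon^3\max(-s,0))$. With the retarded time $s=t-r/\sqrt2$ and $k=k(\omega(s))$, we define
\begin{gather*}
P(r,s)=-\iota(s)\,b(s)^2\,G(r,\omega(s)),\qquad\Psi=P(r,s)e^{-2i\theta},\qquad\Xi=-\frac2{2+k^2}\Psi_t,\\
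\Phi=\Im\Psi,\qquad\Phi_4=\arg\Big(1-\frac{b(t)^2}{x^2}\Big)+\Im\frac{b(t)^2}{x^2}.
\end{gather*}
The harmonic function $\Phi_4$ contains the multipoles of $\varphi_b$ of order four and higher. In the region $r\ge r_0$, our approximate solution is
\begin{equation}\label{wave}
\rho_*=1-\frac4{r^2}+\Im\Xi,\qquad\varphi_*=2\theta+\Phi+\Phi_4 .
\end{equation}
The angular means of $\rho_*$ and $\varphi_*-2\theta$ are $1-4r^{-2}$ and $0$. The function $\Psi$ vanishes for $r\ge r_2:=2(T+1)\epsilon^{-6}$.

When $d(u,a)\le\epsilon^{1/4}$ we write $\varphi=\varphi_a+\psi$. In $r\ge r_0$ we introduce the remainder
\[
n=\rho-\rho_*,\qquad\phi=\varphi-\varphi_*,\qquad\tilde q=|\nabla\phi|^2+n^2+|\nabla n|^2 .
\]
Both $n$ and $\phi$ are even, and they belong to every $H^k$. The quantity to be controlled is the nondecreasing function $N$ defined by
\begin{equation}\label{defN}
N(t)^2:=\epsilon+\sup_{[0,t]}\Big\{\Big(\frac{|a|}\ell-1\Big)^2+|\Sigma(u,a)|+\int_\Omega\chi q+\int(1-\chi)\tilde q\Big\}.
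\end{equation}
Until \S\ref{end} we assume that $t_*\le T\epsilon^{-6}$ and that, on $[0,t_*]$,
\begin{equation}\label{boot}
\cC(u(t),a(t))=0,\qquad d(u(t),a(t))\le\epsilon^{1/4},\qquad N(t)\le\epsilon^{1/3}.
\end{equation}

\subsection{Motion of the vortices}
\begin{lemma}\label{ode}
We have $|\dot a-ia/|a|^2|\le C\epsilon N$. Moreover, there is a $C^1$ function $\Gamma=O(\epsilon)$ such that
\begin{equation}\label{angle}
\frac d{dt}\arg a=\frac1{|a|^2}+\dot\Gamma+O(\epsilon^2N^2).
\end{equation}
\end{lemma}

\begin{proof}
For $l=1,2$, let $Z^l=\nabla^\perp\zeta_l(x-a)$, where $\zeta_1,\zeta_2$ are the components of $\zeta$. These fields are divergence free. Differentiating $\cC(u,a)=0$, and using \eqref{cons} and Lemma \ref{centre}, we get
\[
\pi\dot a_l+O(\epsilon|\dot a|)=-\int\nabla Z^l:\mathbb S .
\]
The matrix $\nabla Z^l$ is bounded by $C\epsilon$, and is supported where $|x-a|\simeq\epsilon^{-1}$. There
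\[
\mathbb S=v_a\otimes v_a+v_a\otimes\nabla\psi+\nabla\psi\otimes v_a+O(q+\epsilon^2|\eta|).
\]
The tensor $v_a\otimes v_a-\frac12|v_a|^2I$ is divergence free away from $\pm a$. So the first term can be evaluated on a small circle around $a$, and it contributes $ia/|a|^2$ to $\dot a$. This is the usual derivation of the point vortex law \cite{CJ,LX}. The terms linear in $\nabla\psi$ contribute at most $C\epsilon N$, and the rest is $O(\epsilon N^2)$. This proves the first claim, and also gives
\[
\frac d{dt}\arg a=\frac1{|a|^2}+\int Y_a\cdot\nabla\psi+O(\epsilon^2N^2).
\]
Here $Y_a$ is supported in $B_{r_0}$ and satisfies $|\nabla_x^l\nabla_a^{l'}Y_a|\lesssim\epsilon^{3+l+l'}$. Since $\psi$ is even, we may replace $Y_a$ by its odd part.

Let $\beta_a$ be the Newtonian potential of $\dv Y_a$, so that $\Delta\beta_a=\dv Y_a$. The source is even and has mean zero. Hence
\[
|\nabla^l\beta_a|+\epsilon^{-1}|\nabla^l\nabla_a\beta_a|\lesssim\epsilon^{2+l}\langle\epsilon x\rangle^{-2-l}.
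\]
By Lemma \ref{centre}, $\dv v_a=0$ and \eqref{cons},
\begin{align*}
\int Y_a\cdot\nabla\psi&=\int\nabla(\chi\beta_a)\cdot\nabla\psi+O(\epsilon^4)\\
&=\int\nabla(\chi\beta_a)\cdot j+O(\epsilon^3)=\frac12\int\chi\beta_a\eta_t+O(\epsilon^3).
\end{align*}
Take $\Gamma=\frac12\int\chi\beta_a\eta$. We have $\|\beta_a\|_2\lesssim\epsilon$ and $\|\dot a\cdot\nabla_a\beta_a\|_2\lesssim\epsilon^3$. Since $N^2\ge\epsilon$, this proves \eqref{angle}.
\end{proof}

In particular $|\dot\vartheta|\le C\epsilon^2N$. Consequently, for $s\le t$ and $l\ge1$,
\begin{equation}\label{smooth}
|b(t)-a(t)|\le C\epsilon^{-1}N(t),\qquad|\vartheta_*^{(l)}(s)|\lesssim\epsilon^{2l}N(t).
\end{equation}

\subsection{Error of the approximation}
We write $F=\cO(A)$ if $|\partial_t^i\nabla^lF|\lesssim\epsilon^{2i}(\epsilon^2+r^{-1})^lA$ on $r\ge r_0$ for all $i$ and $l$. The residuals of \eqref{wave} in \eqref{hydro} are
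\[
F_1=-\partial_t\rho_*-2\dv(\rho_*\nabla\varphi_*),\qquad F_2=-\partial_t\varphi_*-|\nabla\varphi_*|^2+1-\rho_*+\frac{\Delta\sqrt{\rho_*}}{\sqrt{\rho_*}} .
\]
Set $\cF=|F_1|+|\nabla F_1|+|\nabla F_2|+r^{-1}|F_2|$ and $D=\partial_t+\omega(t)\partial_\theta$.

\begin{lemma}\label{ref}
The following hold in $r\ge r_0$.
\begin{enumerate}[label=\emph{(\alph*)},leftmargin=*]
\item Both $\varphi_*-2\theta$ and $\epsilon^{-2}(\rho_*-1)$ are $\cO(\epsilon^2(\sigma^{-2}+\sigma^{-1/2}))$.
\item We have $|n|+|\phi|\lesssim\epsilon^{1/4}$ and $\int_{r\ge r_0}\tilde q+\int_{\Omega\cap B_{2R}}q\le CN^2$.
\item We have $\cF\lesssim\cF'+\cF''$, where
\[
\cF'=\epsilon^6N(\sigma^{-3}+\sigma^{-5/2})+\epsilon^8\sigma^{-5},\qquad\cF''=\epsilon^{10}(N\sigma^{-1/2}+\sigma^{-1})\mathbf 1_{r\le r_2}.
\]
\item On $\cA$ we have $D(\varphi_*-2\theta)=-\vartheta_*'(s)\,\partial_\theta\Phi+\cO(\epsilon^6)$ and
\[
\int_0^{2\pi}\partial_r\Phi\,\partial_\theta\Phi\;r\,d\theta=\pi^2\ell(t)^{-4}+O(\epsilon^4N).
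\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $G=k^2\mathsf g(kr)e^{i(\sqrt2\omega-k)r}$, where $\mathsf g(y)=\frac\pi{4i}H_2^{(2)}(y)e^{iy}$. The expansions of the Hankel function \cite[Chapter 10]{DLMF} give $\mathsf g(y)=y^{-2}+O(y^{-1})$ at zero, and
\[
\mathsf g=O(y^{-2}+y^{-1/2}),\qquad2\mathsf g'+y^{-1}\mathsf g=O(y^{-3}+y^{-5/2}).
\]
These bounds are preserved by $y\partial_y$. Also $(\omega\partial_\omega)^l(\sqrt2\omega-k)=O(\epsilon^6)$, so the exponential factor and its $\omega\partial_\omega$ derivatives are bounded for $r\le r_2$. With $A=\epsilon^2(\sigma^{-2}+\sigma^{-1/2})\mathbf 1_{r\le r_2}$, it follows that
\[
\Psi=\cO(A),\qquad\Xi=\cO(\epsilon^2A),\qquad\Phi_4=\cO(\epsilon^4\sigma^{-4}).
\]
These three bounds are preserved by $\partial_\theta$. Since $\sigma\gtrsim\epsilon$, this proves (a).

For $r_0\le r\le2R$ we have $\Psi=-b(t)^2x^{-2}+O(r^{-1})$, and the error has gradient $O(r^{-2})$. Hence $\nabla(\varphi_*-\varphi_b)$ and $\rho_*-1$ are $O(r^{-2})$ there. By \eqref{smooth}, the $L^2$ norm of $\nabla(\varphi_a-\varphi_b)$ is at most $CN$ on $r\ge r_0$, and $O(\epsilon^2)$ on $\cA$. So we may exchange $q$ and $\tilde q$ in \eqref{defN}, which gives the integral bound in (b). The pointwise bound follows from \eqref{boot}, \eqref{smooth} and these expansions.

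For (c), let $P^\flat=\partial_sP-2i\omega(s)P$, and let $E=\sqrt2\,(2\partial_r+r^{-1})P^\flat\,e^{-2i\theta}$, where $\partial_r$ is taken at fixed $s$. We have $\dot\ell/\ell,\ \dot\omega/\omega=O(\epsilon^6)$ and $\iota'=O(\epsilon^3)$. So \eqref{smooth} and the bounds on $\mathsf g$ give
\[
P^\flat=\cO(\epsilon^2NA),\qquad E=\cO\big(\epsilon^6N(\sigma^{-3}+\sigma^{-5/2})+\epsilon^8NA\big).
\]
In the variables $(r,s)$, the operator $\partial_t^2-2\Delta$ contains no second derivative in $s$. Bessel's equation and the dispersion relation then yield
\[
\Psi_{tt}-2\Delta\Psi=-k^4\Psi+E,\qquad\Psi_{tt}=-k^2(2+k^2)\Psi+\cO(\epsilon^4NA).
\]
In particular $\Delta\Psi+k^2\Psi=-\frac12E+\cO(\epsilon^4NA)$. Since $\partial_s(k^2)=O(\epsilon^{10})$, we deduce
\begin{align*}
\Xi_t+2\Delta\Psi&=-E+\cO(\epsilon^8NA),\\
\Psi_t+\Xi-\tfrac12\Delta\Xi&=-\tfrac12(2+k^2)^{-1}E_t+\cO(\epsilon^6NA).
\end{align*}
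Up to sign, the imaginary parts of the left-hand sides are the terms of $F_1$ and $F_2$ which are linear in the wave and do not involve the background. They satisfy (c).

The rest of $F_1$ is
\[
-2\dv\big((\rho_*-1)\nabla\varphi_*\big)=\cO\big(\epsilon^8(\sigma^{-4}+\sigma^{-5/2})+\epsilon^{10}\sigma^{-1}\mathbf 1_{r\le r_2}\big).
\]
In $F_2$, the term $-4r^{-2}$ in $\rho_*$ cancels $|2\nabla\theta|^2$. What remains is
\begin{multline*}
-\partial_t\Phi_4-\frac4{r^2}\partial_\theta(\Phi+\Phi_4)-|\nabla(\Phi+\Phi_4)|^2+\frac{\Delta\sqrt{\rho_*}}{\sqrt{\rho_*}}-\frac12\Delta\Im\Xi\\
=\cO\big(\epsilon^6(\sigma^{-4}+\sigma^{-5/2})+\epsilon^8\sigma^{-1}\mathbf 1_{r\le r_2}\big).
\end{multline*}
This proves (c).

On $\cA$ we have $\iota=1$, $D\Psi=2i\vartheta_*'(s)\Psi+\cO(\epsilon^8)$ and $D\Phi_4=\cO(\epsilon^6)$. This gives the first claim in (d). For the second, $P^\flat$ contributes $O(\epsilon^4N)$. The Wronskian identity $\Im(\overline HH')(y)=-2/(\pi y)$ for $H=H_2^{(2)}$ shows that the main term is $4\ell^4(\pi k^2/4)^2$. This equals $\pi^2\ell(t)^{-4}(1+O(\epsilon^4))$.
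\end{proof}

\section{Local energy decay}\label{decay}

\subsection{The equation for the remainder}
Subtract from $e$ its first order Taylor polynomial at $(\rho_*,\varphi_*)$. The result is the relative energy density
\[
h=\frac12(\rho_*+n)|\nabla\phi|^2+n\nabla\varphi_*\cdot\nabla\phi+\frac14n^2+\frac{|\nabla n-n\nabla\log\rho_*|^2}{8(\rho_*+n)} .
\]
We regard $h$ as a function of $(x,t,n,\nabla n,\nabla\phi)$, and write $\partial_xh$ and $\partial_th$ for its explicit derivatives. Set $H_\phi=-\dv h_{\nabla\phi}$ and $H_n=h_n-\dv h_{\nabla n}$. Then \eqref{hydro} becomes
\begin{equation}\label{rem}
n_t=2H_\phi+F_1,\qquad\phi_t=-2H_n+F_2\qquad\text{in }r\ge r_0 .
\end{equation}
Let $h_0=\frac12|\nabla\phi|^2+\frac14n^2+\frac18|\nabla n|^2$. By Lemma \ref{ref}(a) and (b),
\begin{equation}\label{hbounds}
\begin{gathered}
|h-h_0|\lesssim\epsilon^{1/4}\tilde q,\qquad|h_{\nabla\phi}-\nabla\phi|+|h_{\nabla n}-\tfrac14\nabla n|\lesssim\epsilon^{1/4}\tilde q^{1/2},\\
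|h_n-\tfrac12n|\lesssim\tilde q+\epsilon\tilde q^{1/2},\qquad|\partial_xh|\lesssim(r^{-2}+\epsilon^6)\tilde q,\\
|\partial_th|\lesssim\epsilon^6\tilde q\quad\text{for }r\ge R .
\end{gathered}
\end{equation}
We write $\phi_0$ for the angular mean of $\phi$, put $\phi_{\ne}=\phi-\phi_0$, and do the same for $n$. By evenness,
\begin{equation}\label{poinc}
\int_0^{2\pi}\phi_{\ne}^2\,d\theta\le\frac14\int_0^{2\pi}(\partial_\theta\phi)^2\,d\theta .
\end{equation}

\subsection{The enclosed mass}
The radial mode will be handled through the excess mass in a disc. Let $\beta=\frac14r^2\chi$. The matrix $\mathbb B=\nabla^2\beta-\frac12\chi I$ is bounded and supported in $\cA$. Define
\begin{align*}
m(t)&=\int\Delta\beta\,\eta+2\big(c_R-2\pi\log\ell(t)\big)+8\int r^{-2}\mathbb B(e_\theta,e_\theta),\\
2\pi M(r,t)&=m(t)+\int_{R\le|x|\le r}(1-\Delta\beta)\,n\qquad\text{for }r\ge2R .
\end{align*}
Since $\|\eta\|_{L^2(\Omega\cap B_{2R})}\le CN$, we have $|m|\le CRN$. Also $\partial_rM=rn_0$. So Cauchy-Schwarz and Hardy's inequality give
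\begin{equation}\label{Mbound}
|M|\le CrN,\qquad\int_{r\ge2R}r^{-4}M^2\,dx\le CN^2 .
\end{equation}
We have $j=h_{\nabla\phi}+\rho_*\nabla\varphi_*$. For $r\ge R$, the angular mean of $r\rho_*\partial_r\varphi_*$ is $O(\epsilon^6)$. Hence conservation of mass gives
\begin{equation}\label{Mt}
\partial_tM=-2r\,(h_{\nabla\phi}\cdot e_r)_0+O(\epsilon^6).
\end{equation}

\begin{lemma}\label{monopole}
Let $\cP_R=\int_{2r_0\le r\le2R}\sigma^4\big(n_0^2+(\partial_r\phi_0)^2\big)$. Then
\[
\int_0^tm^2\le C_0R^2\int_0^t\cP_R+CR^3N(t)^2+O\Big(\int_0^tN^2\Big).
\]
\end{lemma}

\begin{proof}
Let $m_2=\int\beta\eta$. By \eqref{cons} and the identity $\operatorname{tr}\mathbb S+\frac12\eta^2=2e$,
\[
\frac12\ddot m_2=\int\Big(\Delta\beta-\frac12\Delta^2\beta\Big)\eta+2\int\chi e+\int\Big(2\mathbb B:\mathbb S+\frac12\eta^2\operatorname{tr}\mathbb B\Big).
\]
The vortex cores enter the nonlinear terms only through $\int\chi e$, which equals $c_R-2\pi\log\ell+O(N)$ by \eqref{defN}. On $\cA$ we have $\|\eta\|_{L^2}\lesssim N$, and $\mathbb S-4r^{-2}e_\theta\otimes e_\theta$ is $O(N)$ in $L^1$. Therefore
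\begin{equation}\label{m1}
\tfrac12\ddot m_2=m+O(N).
\end{equation}

Next, $\dot m=2\int\nabla\Delta\beta\cdot j+O(\epsilon^6)$. The field $\nabla\Delta\beta$ is radial, supported in $\cA$, and bounded by $C_0/R$. The radial component of $j$ is $\partial_r\varphi+\eta\,\partial_r\varphi$, and the angular mean of $\partial_r\varphi$ is $\partial_r\phi_0$. Hence
\begin{equation}\label{m2}
|\dot m|\le C_0\cP_R^{1/2}+O(N/R).
\end{equation}
Finally, split $m_2$ with the cut-off $\chi_{2r_0}$. The inner part is $O(r_0^3)$, and in the outer part we use $\eta_0=n_0-4r^{-2}$. For a number $\bar m_2$ independent of time, this gives
\begin{equation}\label{m3}
|m_2-\bar m_2|\le C_0R^3\cP_R^{1/2}+O(\epsilon^{-3}).
\end{equation}

Let $t\ge R$. By \eqref{m1} and two integrations by parts,
\[
\int\Upsilon(t')\,m(t-Rt')\,dt'=\frac1{2R^2}\int\Upsilon''(t')\,(m_2-\bar m_2)(t-Rt')\,dt'+O(N(t)).
\]
Using \eqref{m2} on the left and \eqref{m3} on the right, we obtain
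\[
|m(t)|\le C_0\int_{t-R}^t\cP_R^{1/2}+O(N(t)).
\]
We square and integrate this inequality. On $[0,R]$ we use $|m|\le CRN$ instead.
\end{proof}

\subsection{A Morawetz estimate}
Let $\nu=1/\Lg$, and let $\kappa\in(0,\frac12)$ be a small absolute constant, fixed below. With $\partial=r\partial_r$, define
\begin{gather*}
f=\frac{\sigma^{5-\nu}}{(1+\sigma^\kappa)^{(5-2\nu)/\kappa}},\qquad\gamma=\frac fr,\\
p=\frac{\partial\gamma}\gamma=4-\nu-(5-2\nu)\frac{\sigma^\kappa}{1+\sigma^\kappa},\qquad\mu=(1+p)(4-p).
\end{gather*}
The exponent $p$ decreases from $4-\nu$ to $-1+\nu$, and equals $\frac32$ at $r=R$. For small $\kappa$ we have $p\ge1$ on $r\le2R$. Direct computation gives
\begin{equation}\label{weights}
\begin{gathered}
|\partial p|+|\partial^2p|\le C_0\kappa\mu,\qquad\mu\ge\nu,\qquad\mu\ge C_0^{-1}\min(\sigma,\sigma^{-1})^\kappa,\\
f\le C_0\ \text{ for }r\le2r_1,\qquad\gamma\lesssim\epsilon^6\ \text{ for }r\le2r_0\text{ and for }r_1\le r\le2r_1 .
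\end{gathered}
\end{equation}
The second line uses $\epsilon^{-\nu}=e$. Set
\[
\hat q=\tilde q+r^{-2}\phi_{\ne}^2+r^{-4}M^2\mathbf 1_{r\ge2R},\qquad\cB(t)=\int_{r_0\le r\le2r_1}\gamma\mu\,\hat q .
\]
By Lemma \ref{ref}(b), \eqref{poinc} and \eqref{Mbound}, we have $\int_{r\ge r_0}\hat q\le CN^2$. Also
\begin{equation}\label{annulus}
\int_{\cA}\hat q\le CR\,\cB .
\end{equation}

We record the effect of the residuals. On $r\le2r_1$, the ratio $f/\mu$ is $O(\sigma^4)$ for $\sigma\le1$ and $O(\sigma^{1/2})$ for $\sigma\ge1$. Thus
\[
\int_{r_0\le r\le2r_1}\frac{f^2\cF'^2}{\gamma\mu}\lesssim\epsilon^6N^2+\epsilon^7\lesssim\epsilon^6N^2 .
\]
The $L^2$ norms of $\cF''$ on $r\ge r_0$, and of $\cF'$ on $r\ge r_1$, are $O(\epsilon^6N)$. By Cauchy-Schwarz,
\begin{equation}\label{source}
\int_{r\ge r_0}\min(f,1)\,\cF\,\hat q^{1/2}\lesssim\epsilon^3N\cB^{1/2}+\epsilon^6N^2 .
\end{equation}

\begin{proposition}\label{LED}
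For $0\le t\le t_*$,
\[
\int_0^t\cB\le CN(t)^2+O\Big(\epsilon^6\int_0^tN^2\Big),
\]
where $C$ does not depend on $\delta$.
\end{proposition}

\begin{proof}
Let $p_0,c_1>0$ be small absolute constants. The constant $\kappa$ will be chosen after them. Take a smooth function $\alpha(p)\in[0,\frac12]$, with $\alpha=0$ for $p\ge p_0$ and $\alpha=\frac12$ for $p\le p_0/2$. With $\tilde\chi=(1-\chi_{r_0})\chi_{r_1}$, put
\[
X=\tilde\chi fe_r,\qquad g=\tilde\chi\gamma\Big(1+\frac p2-c_1\mu\Big),\qquad g_0=\tilde\chi\gamma\,\alpha(p).
\]
Note that $g_0$ is supported in $r>2R$. The functional
\[
\mathcal M=\frac12\int\Big(nX\cdot\nabla\phi+g\,n\,\phi_{\ne}-g_0\frac Mr\,\partial_r\phi_0\Big)dx
\]
satisfies $|\mathcal M|\le C\int\hat q\le CN^2$.

\textbf{Step 1: Reduction to a quadratic form.} Let $Z=n\dv X-gn_{\ne}-r^{-1}\partial_r(g_0M)$. Using \eqref{rem} and \eqref{Mt}, and integrating by parts, we find
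\begin{align*}
\dot{\mathcal M}=\int\Big[&\partial_iX_l\big(h_{\partial_in}\partial_ln+h_{\partial_i\phi}\partial_l\phi\big)-h\dv X-X\cdot\partial_xh\\
&+h_{\nabla\phi}\cdot\big(\nabla(g\phi_{\ne})+g_0\nabla\phi_0\big)+h_nZ+h_{\nabla n}\cdot\nabla Z\Big]+\mathcal S,
\end{align*}
where
\[
\mathcal S=\frac12\int\Big[F_1(X\cdot\nabla\phi+g\phi_{\ne})+nX\cdot\nabla F_2+gn_{\ne}F_2-g_0\frac Mr\partial_rF_2\Big]+O(\epsilon^8N).
\]
By \eqref{source}, $\mathcal S=O(\epsilon^3N\cB^{1/2}+\epsilon^6N^2)$.

We have $|Z|\lesssim\epsilon^{1/4}\gamma$ pointwise. Moreover $|Z|+|\nabla Z|\lesssim\gamma\hat q^{1/2}$ in $L^2$ of each circle. So, by \eqref{hbounds}, replacing $h$ by $h_0$ and dropping $X\cdot\partial_xh$ costs
\[
O\Big(\epsilon^{1/4}\int_{r_0\le r\le2r_1}\gamma\hat q+\epsilon^6N^2\Big)=O(\epsilon^{1/5}\cB+\epsilon^6N^2).
\]
The same bound covers the terms of $\nabla n\cdot\nabla Z$ in which a derivative falls on a weight, since these gain a factor $r^{-1}\lesssim\epsilon$. By \eqref{weights}, every term containing a derivative of $\tilde\chi$ is $O(\epsilon^6N^2)$. We discard such terms here and below.

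Where $\tilde\chi=1$, the matrix $\nabla X$ has radial and angular eigenvalues $\gamma(1+p)$ and $\gamma$. Also $g,g_0\le\gamma(1+\frac p2)=\frac12\dv X$. Hence the terms quadratic in $\nabla n$ add up to at least $c\int\tilde\chi\gamma\mu|\nabla n|^2$. The other terms split into a nonradial part and a radial part:
\begin{align*}
Q_{\ne}&=\int\tilde\chi\gamma\Big[(1+p)(\partial_r\phi_{\ne})^2+\frac{(\partial_\theta\phi)^2}{r^2}-c_1\mu|\nabla\phi_{\ne}|^2+\frac{c_1}2\mu\,n_{\ne}^2\Big]\\
&\qquad-\frac12\int\tilde\chi\,\Delta\Big(\gamma\Big(1+\frac p2-c_1\mu\Big)\Big)\phi_{\ne}^2,\\
Q_0&=\cP+\frac14\int\tilde\chi\,(\partial^2-2\partial)(\gamma\alpha)\,\frac{M^2}{r^4},
\end{align*}
where
\[
\cP=\int\tilde\chi\gamma\Big[\Big(\frac p2+\alpha\Big)(\partial_r\phi_0)^2+\frac12\Big(1+\frac p2-\alpha\Big)n_0^2\Big].
\]
The last term of $Q_0$ comes from $-\frac12\int r^{-1}(\partial_rg_0)Mn_0$, using $rn_0=\partial_rM$ and an integration by parts.

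\textbf{Step 2: The nonradial part.} In this step the constants in $O(\cdot)$ are absolute. Expanding the square and integrating by parts gives, up to the discarded terms,
\begin{multline*}
\int\tilde\chi\gamma(1+p)(\partial_r\phi_{\ne})^2\\
=\int\tilde\chi\gamma\Big[(1+p)\Big(\partial_r\phi_{\ne}+\frac p{2r}\phi_{\ne}\Big)^2+\Big(\frac{p^2(1+p)}4+O(\kappa\mu)\Big)\frac{\phi_{\ne}^2}{r^2}\Big].
\end{multline*}
On the other hand,
\[
\frac12\Delta\Big(\gamma\Big(1+\frac p2-c_1\mu\Big)\Big)=\frac\gamma{r^2}\Big(\frac{p^2(2+p)}4+O\big((\kappa+c_1)\mu\big)\Big).
\]
So the total coefficient of $\gamma r^{-2}\phi_{\ne}^2$ is $-p^2/4+O((\kappa+c_1)\mu)$. By \eqref{poinc}, on each circle
\[
\int\Big((\partial_\theta\phi)^2-\frac{p^2}4\phi_{\ne}^2\Big)\ge\Big(1-\frac{p^2}{16}\Big)\int(\partial_\theta\phi)^2\ge\frac3{16}(4-p)\int(\partial_\theta\phi)^2 .
\]
Since $\mu\le5\min(1+p,4-p)$, for $c_1$ and $\kappa$ small we obtain
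\[
Q_{\ne}\ge c\int\tilde\chi\gamma\mu\big(|\nabla\phi_{\ne}|^2+r^{-2}\phi_{\ne}^2+n_{\ne}^2\big),
\]
up to the discarded terms.

\textbf{Step 3: The radial part.} Both coefficients in $\cP$ are at least $c(1+p)$, so
\[
\cP\ge c\int\tilde\chi\gamma\mu\big((\partial_r\phi_0)^2+n_0^2\big).
\]
Let $R_1$ be the radius at which $p=-\frac12$. We have
\[
(\partial^2-2\partial)(\gamma\alpha)=\gamma\big(\alpha\,p(p-2)+O_{p_0}(\kappa)\big).
\]
For $\kappa$ small in terms of $p_0$, this is at least $\frac12\gamma$ on $r\ge R_1$. It is at least $-2p_0\gamma$ on $2R\le r\le R_1$. It remains to absorb $p_0\mathcal K$, where
\[
\mathcal K:=\int_{2R\le r\le R_1}\gamma\,r^{-4}M^2\,dx .
\]

In this region $p\le\frac32$, so
\[
\partial\Big(\frac{\gamma M^2}{r^2}\Big)\le-\frac12\frac{\gamma M^2}{r^2}+2\gamma|Mn_0|\le-\frac14\frac{\gamma M^2}{r^2}+4\gamma r^2n_0^2 .
\]
We integrate against $dr/r$, and use $|M(2R)|\le C_0(|m|+R\|n_0\|_{L^2(\cA)})$. For $r\le2R$ we have $1\le p\le4$, hence $\gamma(r)\ge\gamma(2R)(\sigma/2)^4$. For $r\le R_1$, the coefficient of $\gamma n_0^2$ in $\cP$ is at least $\frac18$. Therefore
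\[
\mathcal K\le C_0\big(\cP+\gamma(2R)R^{-2}m^2\big),\qquad\gamma(2R)\,\cP_R\le C_0\cP,
\]
with $C_0$ independent of $p_0$ and $\kappa$. Since $\gamma(2R)\le C_0/R$, Lemma \ref{monopole} gives
\[
\int_0^t\mathcal K\le C_0\int_0^t\cP+CN(t)^2+O\Big(\epsilon^6\int_0^tN^2\Big).
\]
Fix $p_0$ with $C_0p_0\le\frac12$, and then fix $\kappa$. Up to the last two terms above, $\int_0^tQ_0$ now controls the time integrals of $\cP$ and of $\int_{r\ge2R}\tilde\chi\gamma r^{-4}M^2$.

\textbf{Step 4: Conclusion.} By \eqref{weights}, the region where $\tilde\chi\ne1$ contributes $O(\epsilon^6N^2)$ to $\cB$. The previous steps therefore give
\[
c\int_0^t\cB\le\mathcal M(t)-\mathcal M(0)+CN(t)^2+\int_0^tO\big(\epsilon^{1/5}\cB+\epsilon^3N\cB^{1/2}+\epsilon^6N^2\big).
\]
Young's inequality and the bound on $\mathcal M$ finish the proof.
\end{proof}

\section{Proof of the main results}\label{final}

\subsection{The energy in the rotating frame}
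We define
\[
\cH(t):=\int\chi e(u)-\frac\omega2L(u)+\int(1-\chi)h-c_R+2\pi\log\ell-\pi .
\]
Equivalently,
\[
\cH=\Sigma+\pi\Big(\frac{|a|^2}{\ell^2}-1-2\log\frac{|a|}\ell\Big)-\frac\omega2\big(L+2\pi|a|^2\big)+\int(1-\chi)h .
\]
The second term is comparable to $(|a|/\ell-1)^2$, and $h$ is comparable to $\tilde q$. By \eqref{angmom} and Lemma \ref{ref}(b), the third term is at most $C\delta N^2+O(\epsilon)$ in absolute value. Proposition \ref{coercive}(i) then gives $|\cH|\lesssim N^2$ and
\begin{equation}\label{Hcoerc}
N(t)^2\le C\sup_{[0,t]}\cH+C\delta N(t)^2+O(\epsilon).
\end{equation}

\begin{proposition}\label{balance}
For $0\le t\le t_*$,
\[
\cH(t)\le\cH(0)+C\delta\int_0^t\cB+O\Big(\epsilon+\epsilon^6\int_0^tN^2\Big).
\]
\end{proposition}

\begin{proof}
On $\cA$, introduce the vectors
\[
\bu=(\rho,\varphi-2\theta),\qquad\Pi=\Big(\frac{\partial_r\rho}{4\rho},\,\rho\,\partial_r\varphi\Big).
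\]
Define $\bu_*$ and $\Pi_*$ in the same way from $(\rho_*,\varphi_*)$. Then
\[
\tilde\bu:=\bu-\bu_*=(n,\phi),\qquad\tilde\Pi:=\Pi-\Pi_*=(h_{\nabla n}\cdot e_r,\,h_{\nabla\phi}\cdot e_r).
\]
Write $\chi'=\partial_r\chi$. The conservation laws \eqref{cons} give
\[
\frac d{dt}\int\chi e=-\int\chi'\,\Pi\cdot\bu_t,\qquad\dot L=2\int\chi'\,\Pi\cdot\partial_\theta\bu .
\]
Similarly, \eqref{rem} gives
\[
\frac d{dt}\int(1-\chi)h=\int\chi'\,\tilde\Pi\cdot\tilde\bu_t+\int(1-\chi)\big(\partial_th+H_nF_1+H_\phi F_2\big).
\]

Let us call a term \emph{negligible} if it is $O(\epsilon^3N\cB^{1/2}+\epsilon^6N^2)$. In the last integral we move the divergences off $h_{\nabla n}$ and $h_{\nabla\phi}$. By \eqref{hbounds}, \eqref{source} and the bound $\cF\lesssim\epsilon^6$ on $r\ge R$, this integral is negligible. So, up to negligible terms,
\begin{multline}\label{Hdot}
\dot\cH=-\int\chi'\Big(\Pi_*\cdot D\bu_*+\Pi_*\cdot D\tilde\bu+\tilde\Pi\cdot D\bu_*+\omega\,\tilde\Pi\cdot\partial_\theta\tilde\bu\Big)\\
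-\frac{\dot\omega}2L+2\pi\frac{\dot\ell}\ell .
\end{multline}

\textit{The quadratic term.} By \eqref{annulus}, the fourth term in the integral contributes at most $C\epsilon^2\int_\cA\tilde q\le C\delta\cB$.

\textit{The linear terms.} By Lemma \ref{ref}(a) and (d), we have $D\bu_*=\cO(\epsilon^4N)$ on $\cA$. So the third term is negligible, by \eqref{annulus}. For the second term we write
\[
\int\chi'\,\Pi_*\cdot D\tilde\bu=\frac d{dt}\int\chi'\,\Pi_*\cdot\tilde\bu-\int\chi'\,D\Pi_*\cdot\tilde\bu .
\]
Here $\int\chi'\,\Pi_*\cdot\tilde\bu=O(\epsilon^2)$. The first component of $D\Pi_*$ is $O(\epsilon^8)$, and the second is $D\partial_r\varphi_*+O(\epsilon^{10})$. The function $D\partial_r\varphi_*$ is $O(\epsilon^6N)$ and has angular mean zero, so it only sees $\phi_{\ne}$. Hence the last integral is negligible.

\textit{The main terms.} On $\cA$, Lemma \ref{ref} gives
\[
\Pi_*\cdot D\bu_*=-\vartheta_*'(s)\,\partial_r\Phi\,\partial_\theta\Phi+O(\epsilon^{10}).
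\]
By Lemma \ref{ref}(d) and \eqref{smooth}, it follows that
\[
-\int\chi'\,\Pi_*\cdot D\bu_*=\pi^2\ell^{-4}\frac d{dt}\int_0^\infty\chi'(r)\,\vartheta_*\Big(t-\frac r{\sqrt2}\Big)dr+O(\epsilon^6N^2).
\]
The integral in $r$ equals $-\vartheta(t)+O(1)$. By \eqref{angle}, the right-hand side is therefore
\[
-\pi^2\ell^{-4}\Big(\frac1{|a|^2}-\frac1{\ell^2}\Big)+\ell^{-4}\dot\Gamma_1+O(\epsilon^6N^2),\qquad\text{with }\Gamma_1=O(1).
\]
An integration by parts shows that $\int_0^t\ell^{-4}\dot\Gamma_1=O(\epsilon^4)$.

Finally, our choice of $\ell$ gives $2\pi\dot\ell/\ell=\pi^2\ell^{-6}$ and $\dot\omega=-\pi\ell^{-8}$. By \eqref{angmom},
\[
-\frac{\dot\omega}2L+2\pi\frac{\dot\ell}\ell=\pi^2\ell^{-6}\Big(1-\frac{|a|^2}{\ell^2}\Big)+O(\epsilon^6N^2).
\]
The two main contributions add up to
\[
\pi^2\ell^{-6}\Big(2-\frac{|a|^2}{\ell^2}-\frac{\ell^2}{|a|^2}\Big)\le0 .
\]
The terms linear in $|a|/\ell-1$ have cancelled. This is where the constant $3\pi$ in the definition of $\ell$ is needed.

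We now integrate \eqref{Hdot} in time, and bound each negligible term by $\delta\cB+O(\epsilon^6N^2)$.
\end{proof}

\subsection{Closing the estimates}\label{end}

\begin{proof}[Proof of Theorems \ref{main} and \ref{rad}]
\textbf{Step 1: The initial time.} We have $d(u(0),a_0)\lesssim\epsilon^{1/2}$. By Lemma \ref{centre}, the function $\cC(u(0),\cdot)$ has a zero $a(0)$ with $|a(0)-a_0|\lesssim\epsilon^{1/2}\Lg^{1/2}$. We claim that $N(0)^2\lesssim\epsilon$.

The bound on $\int_\Omega\chi q$ is immediate. At $t=0$ the function $\vartheta_*$ is constant and $\Psi$ is supported in $r\le3\epsilon^{-3}$. So $\int(1-\chi)\tilde q\lesssim\|z_0\|_{H^1}^2+\epsilon^3$.

It remains to bound $\Sigma$. Let $U=U_{a_0}$. In $B_{\lambda_0}(a_0)$, the difference $e(U)-e(W(\cdot-a_0))$ is $O(\epsilon^2)$ plus a term with mean zero on circles centred at $a_0$. Outside the two cores, $e(U)-\frac12|v_{a_0}|^2$ is $O(\epsilon)$ in $L^1$. So \eqref{renorm} gives $\Sigma(U,a_0)=O(\epsilon)$. Moreover,
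\[
\Delta U+(1-|U|^2)U=O\big(\langle x-a_0\rangle^{-1}\langle x+a_0\rangle^{-1}\big),
\]
which is $O(\epsilon\Lg^{1/2})$ in $L^2$. Hence adding $z_0$ changes $\int\chi e$ by $O(\epsilon)$. The claim follows, and also $\cH(0)=O(\epsilon)$.

\textbf{Step 2: Improving the bound on $N$.} By Lemma \ref{centre} and the implicit function theorem, the zero $a(0)$ continues to a $C^1$ curve. Let $[0,t_*]\subset[0,T\epsilon^{-6}]$ be any interval on which \eqref{boot} holds. Combining \eqref{Hcoerc} with Propositions \ref{LED} and \ref{balance}, we get
\[
N(t)^2\le C\delta N(t)^2+O\Big(\epsilon+\epsilon^6\int_0^tN^2\Big).
\]
The constant $C$ does not depend on $\delta$, so we can now fix $\delta=\delta(T)$ with $C\delta\le\frac12$. Since $\epsilon^6t_*\le T$, Gr\"onwall's inequality gives
\begin{equation}\label{Nfinal}
N(t)\lesssim\epsilon^{1/2}\qquad\text{on }[0,t_*].
\end{equation}

\textbf{Step 3: Improving the bound on $d$.} By Lemma \ref{growth}, and since $U_a-U_{a_0}=O(\epsilon^{-2}r^{-2})$ at infinity, $\|u-U_a\|_{H^2}$ is bounded by a fixed power of $\epsilon^{-1}$. The same is then true of the $H^2(\Omega)$ norms of
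\[
\chi\psi+(1-\chi)\phi\qquad\text{and}\qquad\chi\eta+(1-\chi)n .
\]
These two functions tend to zero at infinity, and their gradients are $O(N)$ in $L^2(\Omega)$. They differ from $\psi$ and $\eta$ by $O(\epsilon^2)$. So \eqref{BG} gives $\|u-U_a\|_{L^\infty(\Omega)}\lesssim N\Lg^{1/2}$. Proposition \ref{coercive}(ii), with $\tau\simeq\epsilon^{1/2}\Lg^{1/2}$, now yields
\begin{equation}\label{dfinal}
d(u(t),a(t))\lesssim\epsilon^{1/2}\Lg^2\qquad\text{on }[0,t_*].
\end{equation}

\textbf{Step 4: Conclusion.} For small $\epsilon$, the bounds \eqref{Nfinal} and \eqref{dfinal} are strictly stronger than those in \eqref{boot}. Both $N$ and $d$ are continuous in time, and $a$ can be continued as long as \eqref{boot} holds. Hence these bounds hold on all of $[0,T\epsilon^{-6}]$.

Return to the original variables and set $\xi(t)=\epsilon\,a(\epsilon^{-2}t)$. Then \eqref{profile} follows from \eqref{dfinal}, and \eqref{law} follows from \eqref{Nfinal} and Lemma \ref{ode}. This proves Theorem \ref{main}.

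Since $\Sigma=O(\epsilon)$, the quantity $\int\chi e(u)$ has decreased by $2\pi\log(|a|/|a(0)|)+O(\epsilon)$. This is the first assertion of Theorem \ref{rad}. The second follows from Lemma \ref{ref}(b) and \eqref{Nfinal}.
\end{proof}

\end{document}
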